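\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Dil}{\operatorname{Dil}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Smoothing of area non-increasing maps]{Smoothing of area non-increasing Lipschitz maps using mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Lipschitz map between closed Riemannian manifolds can be approximated by smooth maps with an arbitrarily small increase in both its Lipschitz constant and its $2$-dilation. As a consequence, the graph of any area non-increasing Lipschitz map $\R^n\to\R^m$ is the initial value of a smooth graphical mean curvature flow which exists for all time. There is no restriction on the dimensions or on the Lipschitz constant. The method is to run the flow with respect to a sequence of rescaled target metrics, and to show that each run lowers the $2$-dilation by a definite factor.
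\end{abstract}

\maketitle

\section{Introduction}

Maps which do not increase the area of surfaces play an important role in comparison geometry. They are the maps in the scalar curvature theorems of Llarull \cite{Ll} and Goette--Semmelmann \cite{GS}, and their topology has been studied by Gromov and Guth; see \cite{Gu}. They also form a natural class for mean curvature flow in higher codimension, by the following result.

\begin{thm}[Tsui--Wang \cite{TW}]\label{t-TW}
Let $n,m\ge2$ and let $f:\mathbb{S}^n\to\mathbb{S}^m$ be a smooth, strictly area decreasing map between unit spheres. Then mean curvature flow deforms the graph of $f$, through graphs, to the graph of a constant map.
\end{thm}

The area condition makes sense for Lipschitz maps.

\begin{defn}
Let $f:(M,g)\to(N,h)$ be Lipschitz. At a point where $f$ is differentiable, let $\lambda_1\ge\lambda_2\ge\dots\ge0$ be the singular values of $df$. We put
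\[
\Lip(f)=\operatorname*{ess\,sup}_M\lambda_1,\qquad
\Dil(f)=\operatorname*{ess\,sup}_M\lambda_1\lambda_2=\|\Lambda^2df\|_{L^\infty}.
\]
We call $\Dil(f)$ the $2$-dilation of $f$, and say that $f$ is area non-increasing if $\Dil(f)\le1$.
\end{defn}

The question we consider is whether an area non-increasing Lipschitz map can be approximated by smooth maps whose $2$-dilation is at most $1+\e$. For the Lipschitz constant, the corresponding statement follows by convolution; see Greene--Wu \cite{GW} and Lee--Tam \cite[Lemma 3.1]{LT}. That argument rests on the convexity of the condition $\lambda_1\le1$, and the condition $\lambda_1\lambda_2\le1$ is not convex.

\begin{rem}
The map $f(x)=\big((x_1-|x_2|)_+,\,(x_2-|x_1|)_+\big)$ of $\R^2$ has $\Dil(f)=0$. Its convolution with any radial mollifier has derivative $\frac14I$ at the origin, however small the support is. Multiplying $f$ by a constant, we see that convolution can increase the $2$-dilation by any amount.
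\end{rem}

Theorems on area non-increasing maps have so far been carried over to Lipschitz maps by other means. For instance, Cecchini--Hanke--Schick \cite{CHS} develop the theory of Dirac operators twisted by Lipschitz bundles. The closest approximation results that we know are due to Goldstein--Haj{\l}asz. They show that a Lipschitz map on a simply connected Euclidean domain with $\Dil(f)=0$ is a limit of smooth maps with the same property, using a factorization through a tree \cite{GH2}. They also show that the analogous statement can fail when the rank is at most three \cite{GH1}.

We answer the question in all dimensions. A manifold has \emph{bounded geometry} if it is complete, its injectivity radius is positive, and its curvature and each covariant derivative of the curvature are bounded. Closed manifolds and Euclidean spaces are examples. All manifolds are assumed connected.

\begin{thm}\label{t-main}
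Let $(M^n,g)$ and $(N^m,h)$ have bounded geometry, and let $f:M\to N$ be Lipschitz. For every $\e>0$ there are smooth maps $f_j:M\to N$, each with bounded derivatives of all orders, such that
\begin{enumerate}
\item[(i)] $f_j\to f$ uniformly and $df_j\to df$ almost everywhere;
\item[(ii)] $\Lip(f_j)\le\Lip(f)+\e$;
\item[(iii)] $\Dil(f_j)\le\Dil(f)+\e$.
\end{enumerate}
\end{thm}

The same difficulty arises when one tries to start mean curvature flow from a Lipschitz graph. For $u:\R^n\times I\to\R^m$ the flow is the system
\begin{equation}\label{e-flow}
\p_tu=\gamma^{ij}\p_i\p_ju,\qquad \gamma_{ij}=\delta_{ij}+\langle\p_iu,\p_ju\rangle .
\end{equation}
When $m=1$, Ecker--Huisken \cite{EH1,EH2} solved it for all Lipschitz initial data. In higher codimension there are Lipschitz stationary solutions which are not smooth \cite{LO}. The existence results for Lipschitz data known to us assume either a small local Lipschitz norm, as in Wang \cite{W3} and Koch--Lamm \cite{KL}, or a condition preserved by convolution, such as the Hessian bounds on Lagrangian graphs in Chau--Chen--He \cite{CCH}. Results on area decreasing maps, such as \cite{TW,Lu}, start from smooth data. We obtain the following.

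\begin{thm}\label{t-flow}
Let $f:\R^n\to\R^m$ satisfy $\Lip(f)\le L$ and $\Dil(f)\le1$. Then \eqref{e-flow} has a smooth solution $u$ on $\R^n\times(0,\infty)$ such that, for all $t>0$,
\begin{enumerate}
\item[(i)] $\Lip(u(\cdot,t))\le L$ and $\Dil(u(\cdot,t))\le1$;
\item[(ii)] $|u(\cdot,t)-f|\le L\sqrt{2nt}$ and $|D^ku|\le C(n,m,k,L)\,t^{(1-k)/2}$ for $k\ge2$.
\end{enumerate}
Moreover, $Du(x,t)\to Df(x)$ as $t\to0$ at every point $x$ where $f$ is differentiable.
\end{thm}

Thus in Euclidean space area non-increasing maps can be smoothed with no loss in either constant. We do not claim that the solution is unique.

Our proof does not attempt to find a good approximation in one step. Convolution gives a smooth approximation whose $2$-dilation is at most some large number $C$. After dividing the target metric by $C$, this approximation is area non-increasing and can be evolved by mean curvature flow. In the new metric the original map is \emph{strictly} area decreasing almost everywhere. The crucial point is that this strict inequality, although it holds only almost everywhere and only for a nearby map, spreads along the flow to a uniform strict inequality at every point. So $C$ can be replaced by $(1-\theta)C$, and we repeat. The evolution equations that we use are due to Wang \cite{W2} and Tsui--Wang \cite{TW}; the new ingredient is this iteration. We do not know whether Theorem \ref{t-main} holds for the $k$-dilation $\lambda_1\cdots\lambda_k$ with general $k\ge3$.

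Theorem \ref{t-main} transfers strict inequalities from smooth maps to Lipschitz maps, whatever method was used to prove them. We write $\mathcal R$ for scalar curvature.

\begin{cor}\label{c-transfer}
Let $M$ and $(N,h)$ be closed, and fix a homotopy class of maps $M\to N$.
\begin{enumerate}
\item[(i)] For a smooth metric on $M$, the infimum of $\Dil$ over Lipschitz maps in the class equals the infimum over smooth maps in the class.
\item[(ii)] Let $g$ be a continuous metric on $M$ which is a uniform limit of smooth metrics $g_i$ with $\mathcal R(g_i)\ge\sigma$, where $\sigma\in C^0(M)$. Suppose the class contains an area non-increasing Lipschitz map $f:(M,g)\to(N,h)$ with $\sigma>\mathcal R(h)\circ f$. Then there are a smooth metric $\hat g$ and a smooth area non-increasing map $\hat f:(M,\hat g)\to(N,h)$ in the class with $\mathcal R(\hat g)>\mathcal R(h)\circ\hat f$.
\end{enumerate}
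\end{cor}

For example, by (i) and Theorem \ref{t-TW}, a Lipschitz map $\mathbb S^n\to\mathbb S^m$ with $\Dil(f)<1$ is null-homotopic. By (ii), an area extremality theorem for smooth data, such as the one in \cite{GS}, also excludes strict comparison for Lipschitz maps and continuous metrics.

Our last application concerns bi-Lipschitz maps in dimension two. Daneri--Pratelli \cite{DP} approximate an $L$-bi-Lipschitz planar homeomorphism by $CL^{7/3}$-bi-Lipschitz diffeomorphisms. For area preserving maps of a flat torus we keep both the constant $L$ and the area form. For smooth maps, the preservation of the area form along the flow is due to Wang \cite{W1}.

\begin{cor}\label{c-torus}
Let $f$ be an $L$-Lipschitz self-map of a flat two-torus with $\det df=1$ almost everywhere. Then there is a smooth family $u_t$, $t>0$, of area preserving $L$-bi-Lipschitz diffeomorphisms which converges to $f$ as $t\to0$, uniformly and in $W^{1,p}$ for every $p<\infty$.
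\end{cor}

Section \ref{s-mono} contains the maximum principles and a curvature estimate for \eqref{e-flow}. In Section \ref{s-lip} we study solutions which start near a Lipschitz map, and prove the gain in $2$-dilation. The iteration and the remaining proofs are in Section \ref{s-proof}.

\section{Monotonicity along mean curvature flow}\label{s-mono}

We may assume $n\ge2$. In this section and the next we also assume $m\ge n$, which can be arranged by adding constant components to $u$.

We call a smooth solution of \eqref{e-flow} on $\R^n\times[0,T]$ \emph{regular} if $D^ku$ is bounded for each $k\ge1$. We use the following standard facts; see \cite{LSU}. A smooth map with bounded derivatives of all positive orders is the initial value of a unique regular solution for a short time. If $Du$ and $D^2u$ are bounded, then $\gamma^{ij}$ is H\"older continuous in space and time, so the Schauder estimates control all higher derivatives and the solution can be continued.

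The graphs $\Sigma_t\subset\R^n\times\R^m$ of a solution move by mean curvature. Let $\Box=\p_t-\Delta_{\Sigma_t}$, where $\p_t$ is taken along the normal motion. Since the coordinate functions of $\R^{n+m}$ satisfy the heat equation, $\Box$ is given in graph coordinates by
\[
\cL=\p_t-\gamma^{ij}\p_i\p_j .
\]

We recall the computation of \cite{TW}. At a given point choose orthonormal bases $a_i$ of $\R^n$ and $b_\alpha$ of $\R^m$ with $Du(a_i)=\lambda_ib_i$. Put $\lambda_\alpha=0$ for $\alpha>n$, and
\[
e_i=\frac{a_i+\lambda_ib_i}{\sqrt{1+\lambda_i^2}},\quad
\nu_\alpha=\frac{b_\alpha-\lambda_\alpha a_\alpha}{\sqrt{1+\lambda_\alpha^2}},\quad
s_\alpha=\frac{1-\lambda_\alpha^2}{1+\lambda_\alpha^2},\quad
\tau_\alpha=\frac{2\lambda_\alpha}{1+\lambda_\alpha^2},
\]
where $\nu_\alpha=b_\alpha$ for $\alpha>n$. Then $s_1\le s_2\le\cdots$ and $s_\alpha^2+\tau_\alpha^2=1$. Write $h_{\alpha ik}=\langle A(e_i,e_k),\nu_\alpha\rangle$ for the second fundamental form. Let $S$ be the constant bilinear form which is the Euclidean product on $\R^n$ and its negative on $\R^m$. At our point
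\[
S(e_i,e_j)=s_i\delta_{ij},\qquad S(\nu_\alpha,\nu_\beta)=-s_\alpha\delta_{\alpha\beta},\qquad S(e_i,\nu_\alpha)=-\tau_i\delta_{i\alpha}.
\]
Extend $e_i$ to a local orthonormal tangent frame which is parallel along radial geodesics of the given time slice and for which $\p_te_i$ is normal. Regard the $e_i$ as $\R^{n+m}$-valued functions. By the Codazzi equation, at our point they satisfy $\nabla_ke_i=\sum_\alpha h_{\alpha ik}\nu_\alpha$ and $\Box e_i=\sum_{\alpha,j,k}h_{\alpha ik}h_{\alpha jk}e_j$. Hence the functions $S_{ij}=S(e_i,e_j)$ satisfy, at this point,
\begin{equation}\label{e-S}
\nabla_kS_{ij}=-\tau_ih_{ijk}-\tau_jh_{jik},\qquad
\Box S_{ii}=2\sum_{\alpha,k}(s_i+s_\alpha)h_{\alpha ik}^2 .
\end{equation}

\begin{thm}\label{t-mp}
Let $u$ be a regular solution on $\R^n\times[0,T]$ with $\Dil(u(\cdot,0))\le1$ and $\Lip(u(\cdot,0))\le L$.
\begin{enumerate}
\item[(i)] For all $t\in[0,T]$ we have $\Dil(u(\cdot,t))\le1$ and $\Lip(u(\cdot,t))\le L$.
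\item[(ii)] If $\lambda_1\lambda_2=1$ at some point $(x_0,T)$, then $\lambda_1\lambda_2\equiv1$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the continuous function
\[
\varphi=s_1+s_2=\frac{2(1-\lambda_1^2\lambda_2^2)}{(1+\lambda_1^2)(1+\lambda_2^2)} .
\]
It is the sum of the two smallest eigenvalues of $(S_{ij})$. So the smooth function $\tilde\varphi=S_{11}+S_{22}$ touches $\varphi$ from above at the point where the frame was chosen. If $i\in\{1,2\}$ and $\alpha\ne i$, then $s_i+s_\alpha\ge\varphi$. By \eqref{e-S},
\[
\Box\tilde\varphi\ge-2|\varphi||A|^2+4\sum_k\big(s_1h_{11k}^2+s_2h_{22k}^2\big).
\]
Suppose $\varphi<\frac12$ at the point. Then $s_1<\frac14$, and since $Du$ is bounded, $\tau_1$ is bounded below by a positive constant. We have $\nabla_k\tilde\varphi=-2(\tau_1h_{11k}+\tau_2h_{22k})$ and $\tau_1^2-\tau_2^2=(s_2-s_1)\varphi$. Therefore
\[
s_1h_{11k}^2+s_2h_{22k}^2
=\Big(1-\frac{s_1(s_2-s_1)}{\tau_1^2}\Big)\varphi\,h_{22k}^2
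-\frac{s_1}{2\tau_1^2}(\tau_1h_{11k}-\tau_2h_{22k})\nabla_k\tilde\varphi .
\]
It follows that at such a point
\begin{equation}\label{e-super}
\cL\tilde\varphi\ge-C\big(|\tilde\varphi|+|D\tilde\varphi|\big),
\end{equation}
where $C$ depends only on the dimensions and on bounds for $Du$ and $D^2u$.

Let $w=\e e^{Bt}(1+|x|^2)^{1/2}$ with $B>n+2C$. Since $\varphi$ is bounded and initially non-negative, if $\varphi+w$ is not positive everywhere then it has a zero at a first time $t_0>0$. At that point $\tilde\varphi=-w$, $D\tilde\varphi=-Dw$ and $\cL(\tilde\varphi+w)\le0$. But \eqref{e-super} gives $\cL(\tilde\varphi+w)\ge(B-n-2C)w>0$. Letting $\e\to0$, we obtain $\varphi\ge0$, which is the first assertion in (i).

We may assume $L>0$. The function $S_{11}$ touches $s_1$ from above. Since $\varphi\ge0$, \eqref{e-S} gives
\[
\Box S_{11}\ge4s_1\sum_kh_{11k}^2,\qquad \nabla_kS_{11}=-2\tau_1h_{11k}.
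\]
Where $\lambda_1\ge L$, the number $\tau_1$ is bounded below, so $\cL S_{11}\ge-C|DS_{11}|$ there. The preceding argument, applied to $s_1-\frac{1-L^2}{1+L^2}$, shows that $\lambda_1\le L$.

Finally, \eqref{e-super} shows that $\min\{\varphi,\frac12\}$ is a non-negative viscosity solution of $\cL w+C|Dw|+Cw\ge0$, and $\cL$ is uniformly parabolic. By the strong maximum principle (see \cite{DL}), if this function vanishes at $(x_0,T)$ then it vanishes identically. This proves (ii).
\end{proof}

To estimate the curvature we use the volume element $v=\prod_i(1+\lambda_i^2)^{1/2}$. Formula \eqref{e-logv} below is due to Wang \cite{W2}. Its positivity for $2$-dilation less than $\sqrt2$ was used for minimal graphs by Ding--Jost--Xin \cite{DJX}.

\begin{lma}\label{l-v}
At a point where $\lambda_1\lambda_2\le1$ we have $\Box\log v\le-\frac14|A|^2$.
\end{lma}

\begin{proof}
We have $-2\log v=\log\det\big(\frac12(\delta_{ij}+S_{ij})\big)$. Hence
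\[
-2\,\Box\log v=\sum_i\frac{\Box S_{ii}}{1+s_i}+\sum_{i,j,k}\frac{(\nabla_kS_{ij})^2}{(1+s_i)(1+s_j)} .
\]
Using \eqref{e-S}, $\tau_i=\lambda_i(1+s_i)$ and $\tau_i^2=1-s_i^2$, we find
\begin{equation}\label{e-logv}
-\Box\log v=|A|^2+\sum_{i,j,k}\lambda_i\lambda_jh_{ijk}h_{jik}.
\end{equation}
The terms with $i=j$ are non-negative. In the others $0\le\lambda_i\lambda_j\le1$, and we divide them into groups which involve disjoint sets of components of $A$.

For distinct $i,j,k$ put $a=h_{ijk}$, $b=h_{jki}$, $c=h_{kij}$. These components contribute $2(a^2+b^2+c^2)$ to $|A|^2$. They contribute $2(p\,ab+q\,bc+r\,ca)$ to the sum, with $p,q,r\in[0,1]$. At most two of the three products are negative, so after renaming this contribution is at least $-2|a|(|b|+|c|)\ge-\sqrt2(a^2+b^2+c^2)$.

For $i\neq j$ put $a=h_{iij}$ and $b=h_{jii}$. These components contribute $2a^2+b^2$ to $|A|^2$, and $2\lambda_i\lambda_jab\ge-(2a^2+b^2)/\sqrt2$ to the sum.

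Thus the right side of \eqref{e-logv} is at least $(1-1/\sqrt2)|A|^2\ge\frac14|A|^2$.
\end{proof}

\begin{lma}\label{l-time}
Let $u$ be continuous on $\R^n\times[0,T]$ and a smooth solution of \eqref{e-flow} for $t>0$, with $\Lip(u(\cdot,t))\le L$ for all $t$. Then $|u(x,t)-u(x,0)|\le L\sqrt{2nt}$. If $u(\cdot,0)$ is affine, then $u$ is independent of $t$.
\end{lma}

\begin{proof}
Since $0<(\gamma^{ij})\le I$, the functions $|x-x_0|^2+2nt$ and $(|x-x_0|^2+2nt)^{1/2}$ are supersolutions for $\cL$. The first shows that the maximum principle holds for functions of linear growth. For a unit vector $e$, compare $\langle u-u(x_0,0),e\rangle$ with $L$ times the second to get the estimate. If $u(\cdot,0)$ is affine, the components of $u-u(\cdot,0)$ solve $\cL w=0$ with zero initial value, so they vanish.
\end{proof}

\begin{thm}\label{t-est}
Let $u$ be as in Theorem \ref{t-mp}. Then
\begin{equation}\label{e-est}
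|D^ku|\le C_k(n,m,L)\,t^{(1-k)/2},\qquad k\ge2,
\end{equation}
and $u$ extends to a solution on $\R^n\times[0,\infty)$ which is regular on every bounded time interval.
\end{thm}

\begin{proof}
By the standard facts recalled above, it is enough to prove \eqref{e-est} for $k=2$. Suppose that it fails. Then there are solutions $u_j$ for which $\sup t|D^2u_j|^2$ is finite but tends to infinity. Choose points at which half of the supremum is attained, and rescale parabolically so that $|D^2u_j|=1$ there. A subsequence converges smoothly to a solution $u$ on $\R^n\times(-\infty,0]$ with
\[
u(0,0)=0,\qquad |D^2u|(0,0)=1,\qquad |D^2u|\le2,\qquad \lambda_1\le L,\qquad\lambda_1\lambda_2\le1 .
\]

Let $\rho=(4\pi|t|)^{-n/2}e^{-|X|^2/4|t|}$, where $X$ is the position vector of $\Sigma_t$. Huisken's monotonicity formula \cite{Hu,EH1} states that, for a function $w$ with bounded derivatives,
\[
\frac{d}{dt}\int_{\Sigma_t}w\rho=\int_{\Sigma_t}\Big(\Box w-w\Big|H+\frac{X^\perp}{2|t|}\Big|^2\Big)\rho .
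\]
The function $\Theta(t)=\int_{\Sigma_t}\rho$ is bounded by $(1+L^2)^{n/2}$. It is non-increasing and tends to $1$ as $t\to0$. Now take $w=\log v$, which is bounded and non-negative. Lemma \ref{l-v} gives $\int_{-\infty}^{-1}\int_{\Sigma_t}|A|^2\rho\,dt<\infty$. So there are $t_j\to-\infty$ with $|t_j|\int_{\Sigma_{t_j}}|A|^2\rho\to0$.

Put $w_j(x)=|t_j|^{-1/2}u(|t_j|^{1/2}x,t_j)$. These maps are $L$-Lipschitz, and $w_j(0)$ is bounded by Lemma \ref{l-time}. The choice of $t_j$ means that $D^2w_j\to0$ in $L^2_{loc}$. By the Poincar\'e inequality, a subsequence converges to an affine map, locally uniformly and in $W^{1,2}_{loc}$. The Gaussian area of an affine $n$-plane is at most $1$, so $\lim_j\Theta(t_j)\le1$. Hence $\Theta\equiv1$, and the monotonicity formula gives $\Sigma_t=\sqrt{-t}\,\Sigma_{-1}$. Since $|A|$ stays bounded as $t\to0$, it follows that $A\equiv0$. This contradicts $|D^2u|(0,0)=1$.
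\end{proof}

\section{Mean curvature flow near Lipschitz initial data}\label{s-lip}

We need two facts about rough data. The first is that the bound on $2$-dilation passes to limits. Suppose $f_j\to f$ locally uniformly, with locally uniformly bounded Lipschitz constants. Then $\Lambda^2Df_j\to\Lambda^2Df$ weakly-$*$ in $L^\infty_{loc}$, by the weak continuity of minors. Since the operator norm is convex, on every bounded open set we have
\begin{equation}\label{e-lsc}
\Dil(f)\le\liminf_j\Dil(f_j).
\end{equation}
The second fact is the following.

\begin{lma}\label{l-trace}
Let $u$ be as in Lemma \ref{l-time} and satisfy \eqref{e-est}. If $f=u(\cdot,0)$ is differentiable at $x$, then $Du(x,t)\to Df(x)$ as $t\to0$.
\end{lma}

\begin{proof}
The solutions $u_r(y,s)=r^{-1}\big(u(x+ry,r^2s)-f(x)\big)$ satisfy the same estimates as $u$. Their initial values converge locally uniformly to the linear map $Df(x)$ as $r\to0$. By Lemma \ref{l-time} and \eqref{e-est}, every sequence $r_j\to0$ has a subsequence along which $u_r$ converges, locally uniformly for $s\ge0$ and smoothly for $s>0$. By Lemma \ref{l-time} again, the limit is the linear map $Df(x)$ at all times. Hence $Du(x,r^2)=Du_r(0,1)\to Df(x)$.
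\end{proof}

The next theorem is the main step. It is important that $f$ is only assumed to be uniformly close to the initial value, and that $\theta$ does not depend on any higher derivatives of the initial value.

\begin{thm}\label{t-gain}
For $L>0$ and $d\in[0,1)$ there is $\theta=\theta(n,m,L,d)\in(0,1)$ with the following property. Let $u$ be a regular solution on $\R^n\times[0,T]$ with $\Lip(u(\cdot,0))\le L$ and $\Dil(u(\cdot,0))\le1$. Suppose there is a map $f:\R^n\to\R^m$ with
\[
\Lip(f)\le L,\qquad\Dil(f)\le d,\qquad \sup_{\R^n}|u(\cdot,0)-f|\le\theta\sqrt T .
\]
Then $\Dil(u(\cdot,T))\le1-\theta$.
\end{thm}

\begin{proof}
Suppose not. After scaling and translating, we obtain solutions $u_j$ on $\R^n\times[0,1]$ and maps $f_j$ as in the statement, with
\[
f_j(0)=0,\qquad\sup|u_j(\cdot,0)-f_j|\to0,\qquad (\lambda_1\lambda_2)(Du_j(0,1))\to1 .
\]
We apply Theorem \ref{t-mp}(i), Lemma \ref{l-time} and Theorem \ref{t-est}. Along a subsequence, $f_j\to f$ locally uniformly, and $u_j\to u$ locally uniformly on $\R^n\times[0,1]$ and smoothly for $t>0$. The limit has initial value $f$, and $\Dil(f)\le d$ by \eqref{e-lsc}.

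For each $t_0\in(0,1)$ the solution $u$ is regular on $[t_0,1]$. It satisfies $\lambda_1\lambda_2\le1$, with equality at $(0,1)$. By Theorem \ref{t-mp}(ii), $\lambda_1\lambda_2\equiv1$ on $\R^n\times(0,1]$. By Lemma \ref{l-trace}, $Df$ has $\lambda_1\lambda_2=1$ at every point of differentiability of $f$. Since almost every point is of this kind, this contradicts $\Dil(f)\le d<1$.
\end{proof}

\section{Proof of Theorem \ref{t-main}}\label{s-proof}

Let $f:M\to N$ be as in the theorem, and put $L=\Lip(f)$ and $D=\Dil(f)$. We may assume $L>0$. We will work at a length scale $\delta\to0$, so that the curvatures of $M$ and $N$ disappear in the limit. For $p\in M$ and a map $F$ within distance $O(\delta)$ of $f$, choose orthonormal bases at $p$ and $f(p)$ and write
\[
F^{p,\delta}(x)=\delta^{-1}\exp_{f(p)}^{-1}\big(F(\exp_p\delta x)\big).
\]
For small $\delta$ this is defined on any given ball of $\R^n$. In these coordinates $\delta^{-2}g$ and $\delta^{-2}h$ converge to the Euclidean metrics in $C^\infty_{loc}$, uniformly in $p$.

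\begin{defn}
A number $C>0$ is \emph{admissible} if there are smooth maps $f_\delta:M\to N$, defined for all small $\delta>0$, and constants $K,K_1,K_2,\dots>0$ independent of $\delta$, such that
\begin{enumerate}
\item[(a)] $\sup_Md_h(f_\delta,f)\le K\delta$ and $|\nabla^kdf_\delta|\le K_k\delta^{-k}$ for $k\ge1$;
\item[(b)] $\limsup_{\delta\to0}\Lip(f_\delta)\le L$ and $\limsup_{\delta\to0}\Dil(f_\delta)\le C$;
\item[(c)] $f_\delta^{p,\delta}\to df_p$ locally uniformly whenever $f$ is differentiable at $p$.
\end{enumerate}
\end{defn}

By (a), the convergence in (c) is smooth. It is therefore enough to show that for every $\eta>0$ some $C\le D+\eta$ is admissible. We begin with the usual smoothing; compare \cite{GW,Ka} and \cite[Lemma 3.1]{LT}.

\begin{lma}\label{l-start}
The number $L^2$ is admissible.
\end{lma}

\begin{proof}
Fix a radial mollifier $\zeta(|x|)$ on $\R^n$. Let $f_\delta(x)$ be the minimum point near $f(x)$ of
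\[
q\longmapsto\int_Md_h(q,f(y))^2\,\zeta\big(d_g(x,y)/\delta\big)\,d\mathrm{vol}_g(y).
\]
For small $\delta$ this is a well defined smooth map \cite{Ka}. In the rescaled coordinates the metrics converge to the Euclidean ones, and $f^{p,\delta}$ is $(L+o(1))$-Lipschitz on each fixed ball. The variable $x$ enters the integral only through the smooth kernel. So the implicit function theorem shows that $f_\delta^{p,\delta}-\zeta*f^{p,\delta}\to0$ in $C^\infty_{loc}$, uniformly in $p$. Convolution with $\zeta$ does not increase Lipschitz constants and fixes linear maps. This gives (a), (b) and (c), because $\lambda_1\lambda_2\le\lambda_1^2$.
\end{proof}

\begin{lma}\label{l-step}
For each $\eta>0$ there is $\theta=\theta(n,m,L,D,\eta)\in(0,1)$ such that, if $C\ge D+\eta$ is admissible, then $(1-\theta)C$ is admissible.
\end{lma}

\begin{proof}
Let $f_\delta$ be a family for $C$, and replace $h$ by $C^{-1}h$. With respect to the new metric,
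\[
\Lip(f)=L':=\frac{L}{\sqrt C}\le\frac L{\sqrt\eta},\qquad
\Dil(f)\le d:=\frac D{D+\eta}<1,\qquad
\limsup_{\delta\to0}\Dil(f_\delta)\le1 .
\]
Let $\theta=\theta(n,m,L/\sqrt\eta,d)$ be given by Theorem \ref{t-gain}. Put $T=(K/\theta)^2$, where $K$ is the constant in (a) for the new metric.

Consider the parabolic system
\begin{equation}\label{e-mfd}
\p_tF=\tr_{g+F^*h}\nabla dF,\qquad F(\cdot,0)=f_\delta .
\end{equation}
This is the mean curvature flow of the graph in $M\times N$, and it is \eqref{e-flow} in the Euclidean case. For the rest of the proof we use the metrics $\delta^{-2}g$ and $\delta^{-2}h$, and rescale time accordingly. These metrics have uniformly bounded geometry, and by (a) all derivatives of $f_\delta$ are bounded independently of $\delta$. By local existence theory there are $T_0\in(0,T]$ and $\Lambda_0$, independent of small $\delta$, such that \eqref{e-mfd} has a solution $F_\delta$ on $[0,T_0]$ with $|dF_\delta|\le L'+1$ and $|\nabla dF_\delta|\le\Lambda_0$. Here $|dF_\delta|$ is the operator norm.

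We claim that for small $\delta$ the solution exists on $[0,T]$, with all derivatives bounded independently of $\delta$. Let $\Lambda=\max\{\Lambda_0,C_2T_0^{-1/2}\}+1$, where $C_2=C_2(n,m,L')$ is the constant in \eqref{e-est}. Let $T_\delta\in[T_0,T]$ be the largest time up to which the solution exists and satisfies
\[
|dF_\delta|\le L'+2,\qquad|\nabla dF_\delta|\le\Lambda+1 .
\]
By the Schauder estimates, all derivatives are uniformly bounded on $[0,T_\delta]$, and the solution continues beyond $T_\delta$.

Take any $\delta_j\to0$ and $p_j\in M$. Along a subsequence, $T_{\delta_j}\to T_*$ and the maps $F_{\delta_j}^{p_j,\delta_j}$ converge smoothly on compact sets to a regular solution $u$ of \eqref{e-flow} on $\R^n\times[0,T_*]$. Also $f^{p_j,\delta_j}$ converges locally uniformly to a map $f_\infty:\R^n\to\R^m$. By (a), (b) and \eqref{e-lsc},
\begin{equation}\label{e-limit}
\begin{gathered}
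\Lip(u(\cdot,0))\le L',\qquad\Dil(u(\cdot,0))\le1,\\
\Lip(f_\infty)\le L',\qquad\Dil(f_\infty)\le d,\qquad|u(\cdot,0)-f_\infty|\le K=\theta\sqrt T .
\end{gathered}
\end{equation}
Theorems \ref{t-mp} and \ref{t-est} give $|Du|\le L'$ and $|D^2u|\le\Lambda-1$ at time $T_*$. If $T_{\delta_j}<T$ for all $j$, we could choose $p_j$ so that $|dF_{\delta_j}|\ge L'+1$ or $|\nabla dF_{\delta_j}|\ge\Lambda$ at $(p_j,T_{\delta_j})$, and this would be a contradiction. The claim follows.

Define $\hat f_\delta=F_\delta(\cdot,T)$. The uniform bounds on $\p_tF_\delta$ and on the spatial derivatives give (a) for $\hat f_\delta$, with new constants. For arbitrary $\delta_j\to0$ and $p_j\in M$, the limit $u$ above is defined on $[0,T]$ and satisfies \eqref{e-limit}. By Theorems \ref{t-mp} and \ref{t-gain},
\[
\Lip(u(\cdot,T))\le L',\qquad\Dil(u(\cdot,T))\le1-\theta .
\]
Choosing the $p_j$ to nearly maximize $\lambda_1$, or $\lambda_1\lambda_2$, we conclude that
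\[
\limsup_{\delta\to0}\Lip(\hat f_\delta)\le L',\qquad\limsup_{\delta\to0}\Dil(\hat f_\delta)\le1-\theta .
\]
For the original metric $h$ this is (b) with $(1-\theta)C$ in place of $C$.

Finally, suppose that $f$ is differentiable at $p$ and take $p_j=p$. By (c) for $f_\delta$, every limit $u$ has the linear initial value $df_p$. By Lemma \ref{l-time}, $u(\cdot,T)=df_p$. This is (c) for $\hat f_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $\eta=\e/2$. Start with the admissible number $L^2$ of Lemma \ref{l-start}, and apply Lemma \ref{l-step} as long as the current number is at least $D+\eta$. Since $\theta$ is the same at each step, after finitely many steps we reach an admissible $C<D+\eta$. The corresponding maps $f_{\delta_j}$, for a sequence of small $\delta_j\to0$, have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-flow}]
We may assume $L>0$. By Theorem \ref{t-main} there are smooth maps $f_j:\R^n\to\R^m$ with bounded derivatives of all positive orders, which converge uniformly to $f$ and satisfy $\Lip(f_j)\le L+\frac1j$ and $\Dil(f_j)\le1+\frac1j$. Choose $c_j\to1$ so that $c_jf_j$ has Lipschitz constant at most $L$ and $2$-dilation at most $1$. By Theorem \ref{t-est} there is a solution $u_j$ on $\R^n\times[0,\infty)$ with initial value $c_jf_j$.

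By Theorem \ref{t-mp}, Lemma \ref{l-time} and \eqref{e-est}, a subsequence of $u_j$ converges, locally uniformly for $t\ge0$ and smoothly for $t>0$. The limit is a solution satisfying (i) and (ii). The last assertion is Lemma \ref{l-trace}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-transfer}]
Uniformly close maps into $N$ are homotopic, so (i) is immediate from Theorem \ref{t-main}. In (ii), the $2$-dilation of $f$ with respect to $g_i$ is at most $1+o(1)$. Theorem \ref{t-main} gives smooth maps $f_i\to f$ whose $2$-dilation with respect to $g_i$ is at most $1+\e_i$, where $\e_i\to0$. Then $f_i$ is area non-increasing for $\hat g_i=(1+\e_i)g_i$. For large $i$ it lies in the given class, and
\[
\mathcal R(\hat g_i)\ge(1+\e_i)^{-1}\sigma>\mathcal R(h)\circ f_i .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-torus}]
Write the torus as $\R^2/\Gamma$ and lift $f$ to $\R^2$. There is a linear map $P$ with $f(x+z)=f(x)+Pz$ for all $z\in\Gamma$. The number $\det P$ is the mean value of $\det Df$, so it equals $1$.

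In the proof of Theorem \ref{t-flow}, take the $f_j$ to be lifts of approximations given by Theorem \ref{t-main} on the torus. By uniqueness of regular solutions, $u_j(x+z,t)=u_j(x,t)+c_jPz$. Hence the limit $u(\cdot,t)$ descends to a self-map $u_t$ of the torus of degree one. Its Jacobian has mean value $1$ and absolute value at most $1$, so it is identically $1$. Thus $u_t$ is an area preserving covering map of degree one, and hence a diffeomorphism. Its singular values satisfy $\lambda_1\le L$ and $\lambda_2=\lambda_1^{-1}\ge L^{-1}$, so it is $L$-bi-Lipschitz. The convergence as $t\to0$ follows from Theorem \ref{t-flow} and dominated convergence.
\end{proof}

\end{document}
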